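\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{assumption}{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\WF}{\operatorname{WF}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\supp}{\operatorname{supp}}

\title[Recovery of the causal past from one random wave]{Recovery of the causal past from one passive observation of a random semilinear wave}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study a passive inverse problem for a semilinear wave equation which violates the null condition, on a time-dependent Lorentzian manifold of dimension at least four. The initial data are Gaussian. The manifold, the nonlinearity and the covariance are all unknown. Provided that light rays do not focus perfectly, one sample of the wave, observed in an arbitrarily small open set, almost surely determines the entire causal past of that set up to a conformal diffeomorphism. The corresponding statement for the linear equation is false.
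\end{abstract}
\maketitle

\section{Introduction}

Let $N$ be a closed manifold of dimension $n\geq3$. Equip $M=[0,T]\times N$ with a smooth Lorentzian metric
\[
g=-\beta(t,x')\dd t^2+\kappa(t,x'),
\]
where $\beta>0$ and each $\kappa(t,\cdot)$ is Riemannian. We write $x=(t,x')$ and $M^\circ=(0,T)\times N$. Our object is a real solution of
\begin{equation}\label{maineq}
\begin{aligned}
\square_gu+H(x,u,\dd u)&=0&&\text{on }M,\\
(u,\partial_tu)&=(f_0,f_1)&&\text{on }\{t=0\},
\end{aligned}
\end{equation}
where $H(x,z,p)$ is a smooth real function of $z\in\R$ and $(x,p)\in T^*M$.

The initial data are random. Let $\Omega=(1-\Delta_{\kappa/\beta})^{1/2}$ at $t=0$, and encode the data by the complex function $f=f_0-i\Omega^{-1}f_1$. We take
\begin{equation}\label{law}
f=f_*+(A+A')W.
\end{equation}
Here $f_*$ is smooth and deterministic, $W$ is a complex white noise on $(N,\kappa/\beta)$, and $A$ is a classical elliptic pseudodifferential operator of order $-m$, with $m\geq5n+14$. The lower order term $A'$ is real linear and maps $H^s$ continuously to $H^{s+m+1}$ for every $s$, and $A+A':L^2\to H^m$ is invertible. Thus the wave starts with random phases and with an arbitrary smooth, inhomogeneous, anisotropic power law spectrum. Denote the law of $f$ by $\mu$, and call $(M,g,H,\mu)$ a \emph{model}. An observer who knows no part of the model records $u|_U$, for one sample of $f$, on an open set $U\subset M^\circ$. We ask how much of $(M,g)$ this record determines.

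For \emph{active} measurements there is an extensive theory. Kurylev, Lassas and Uhlmann \cite{KLU} discovered that the interaction of nonlinear waves makes it possible to recover a time-dependent metric from a source-to-solution map; see also \cite{LUW,FLO}. Hintz, Uhlmann and Zhai recovered the nonlinearity \cite{HUZ1} and the metric \cite{HUZ2} from boundary measurements. Derivative nonlinearities were treated in \cite{WZ,UZ}, and general smooth nonlinearities in \cite{CLZ}. For the linear equation, see \cite{AFO,ORS}. In these works the experimenter chooses infinitely many sources, and the region recovered lies in the future of the sources and in the past of the receivers. If both are placed in $U$, this region shrinks with $U$.

For \emph{passive} measurements less is known. The passive theorems of \cite{KLU,HU} assume that each point of the unknown region emits light, and that the light cones of the individual points are observed separately. Imaging with ambient noise \cite{CdV} needs no such sources. Helin, Lassas, Oksanen and Saksala \cite{HLOS} proved that one sample of a wave driven by white noise determines a Riemannian metric. Their result concerns a time-independent medium and a known noise law, and uses averages over arbitrarily long times. In a time-dependent medium observed for a finite time, such averages are not available. In fact, one cannot recover the past from a \emph{linear} wave with data \eqref{law}, even if the full law of $u|_U$ is given (Proposition \ref{linear}).

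To state the result, let $J^-(U)$ be the set of points of $M$ from which $U$ can be reached by a future directed causal curve. We make two assumptions.

\begin{assumption}\label{A1}
The null condition fails: for almost every $(x,z,p)$, the Hessian $H_{pp}(x,z,p)$ is not a multiple of $g^{-1}(x)$.
\end{assumption}

\begin{assumption}\label{A2}
For any two distinct points $q,q'\in M$, the null directions at $q$ whose geodesics pass through $q'$ form a set of measure zero.
\end{assumption}

Assumption \ref{A1} holds for $H=(\partial_tu)^2$ and for the nonlinear damping $H=-(\partial_tu)^3$. Assumption \ref{A2} holds when null geodesics have no conjugate points, but it also permits cut points, caustics and multiple images. Indeed, if it fails, then the map taking a null direction at $q$ to the position of its geodesic at time $t(q')$ is somewhere constant to infinite order.

Let $\mathcal O$ be the set of data for which the solution exists on $M$. It has positive probability whenever it is nonempty, for instance when $H(x,0,0)=0$; see Section \ref{wellposed}.

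\begin{theorem}\label{main}
Every model satisfying Assumptions \ref{A1} and \ref{A2} has a set of data $\mathcal G\subset\mathcal O$, depending on that model only, such that $\mu(\mathcal O\setminus\mathcal G)=0$ and the following holds.

Consider two such models $(M^{(j)},g^{(j)},H^{(j)},\mu^{(j)})$, $j=1,2$, and solutions $u^{(j)}$ with data in $\mathcal G^{(j)}$. Let $U^{(j)}$ be nonempty open subsets of the interiors, and suppose that
\[
u^{(1)}=u^{(2)}\circ\Psi_0\quad\text{on }U^{(1)}
\]
for a diffeomorphism $\Psi_0:U^{(1)}\to U^{(2)}$. Then $\Psi_0$ extends to a diffeomorphism
\[
\Psi:J^-(U^{(1)})\to J^-(U^{(2)})
\]
which preserves the time orientation and satisfies $\Psi^*g^{(2)}=c\,g^{(1)}$ with $c$ smooth and positive.
\end{theorem}

The solution need not be small. The region is optimal, by finite speed of propagation. It includes the interior of the past light cone, from which in general no light ray reaches $U$. The conformal factor cannot be recovered, since a change of it can be absorbed into $H$.

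The strategy is as follows. High frequency waves in $u$ are attenuated or amplified by the one-form $\omega=H_p(x,u,\dd u)^\flat$. The high frequency intensity of one sample therefore gives the light ray transform of $\omega$, up to an unknown smooth function. Interactions of pairs of random waves make $\dd\omega$ singular in every spacelike direction. The wave front set of the intensity then shows which light rays have met, and this determines the region joined to $U$ by light rays. Next, the statistics of the same singularities reveal the intensity of $u$ at the points of that region, in almost all directions. These points can now serve as observers, and one repetition of the argument reaches all of $J^-(U)$.

Several ingredients have precedents. One sample of a Gaussian field determines the principal symbol of its covariance; see \cite{BJR}, and \cite{LPS,CHL} for inverse problems. We obtain statistics by choosing the base point at random, as in \cite{Bourgain}. The expansion in Section \ref{twowaves} is a paraproduct argument in the manner of \cite{Bony}. The spacelike microlocal inversion of the light ray transform is due to \cite{LOSU}, and the description of a spacetime by its skies goes back to Penrose; see \cite{LeBrun,Low}.

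Section \ref{wellposed} concerns the forward problem. In Section \ref{statistics} we compute the high frequency statistics of $u$ and $\dd\omega$. In Section \ref{recovery} we recover the geometry and prove Theorem \ref{main}. Section \ref{discussion} discusses the linear equation and the limits of the result.

\section{Well-posedness for random initial data}\label{wellposed}

Put $d=n+1$ and $\alpha=m-n/2$. We define $\mathcal O$ precisely as the set of $f\in H^d(N;\mathbb C)$ for which \eqref{maineq} has a solution
\[
u_f\in\mathcal C([0,T];H^d)\cap\mathcal C^1([0,T];H^{d-1}).
\]
Since $d>n/2+2$, the energy method \cite[Chapter 16]{Taylor} shows that $\mathcal O$ is open, and that $u_f$ is unique, belongs to $\mathcal C^2(M)$ and depends smoothly on $f$. For every integer $k\geq d$, the Moser estimates give
\begin{equation}\label{tame}
\|u_f\|_{H^k(M)}\leq C\bigl(k,\|u_f\|_{\mathcal C^1(M)}\bigr)\bigl(1+\|f\|_{H^k}\bigr),
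\end{equation}
where the higher time derivatives are estimated from the equation.

By Weyl's law and the law of large numbers, $W$ belongs almost surely to the Besov space $B^{-n/2}_{2,\infty}$. Hence $f\in B^\alpha_{2,\infty}\subset H^d$. If $\chi_0\in\mathcal C_c^\infty(\R)$ equals $1$ near $0$, this gives, for $0<h<1$,
\begin{equation}\label{besov}
\begin{aligned}
\|(1-\chi_0(h\Omega))f\|_{H^k}&\leq C_kh^{\alpha-k},&&k<\alpha,\\
\|\chi_0(h\Omega)f\|_{H^k}&\leq C_kh^{\alpha-k},&&k>\alpha.
\end{aligned}
\end{equation}
The Cameron--Martin space of $\mu$ is $H^m$, which is dense in $H^d$. So every nonempty open subset of $H^d$ has positive probability.

\begin{lemma}\label{dense}
For almost every $f\in\mathcal O$, the set of $x$ at which $H_{pp}(x,u_f,\dd u_f)$ is not a multiple of $g^{-1}$ is dense in $M$.
\end{lemma}

\begin{proof}
By Assumption \ref{A1} and Fubini's theorem, there is a countable dense set of $x\in M^\circ$ for which the exceptional $(z,p)$ form a null set. Fix such an $x$. The map $f\mapsto(u_f(x),\dd u_f(x))$ is a submersion, because the linearized equation can be solved backwards from the time slice through $x$. Near any point of $\mathcal O$, its differential is therefore invertible on a fixed finite dimensional subspace of $H^m$. The conditional measures of $\mu$ on the translates of this subspace have densities. Consequently the preimage of a null set has probability zero.
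\end{proof}

\section{High frequency statistics of one wave}\label{statistics}

\subsection{Notations and preliminaries}

A \emph{chart} is a smooth embedding $\Xi$ into $M^\circ$ of a neighborhood of a closed ball $\overline O\subset\R^d$. We usually omit the pullback by $\Xi$ from the notation. The parameter $h$ tends to zero along the sequence $2^{-k}$. For $\psi\in\mathcal C_c^\infty(\R^d\setminus0)$, the expression $\psi(hD)w$ denotes the Fourier multiplier applied to $w$ after a smooth cutoff which equals $1$ near $\overline O$. Changing the cutoff changes the result by $O(h^\infty)$ near $\overline O$. We use the semiclassical calculus of \cite{Zworski}. We write $G(\xi)=g^{-1}(\xi,\xi)$, and $L_x^*M$ for the cone of nonzero null covectors at $x$.

Let $F_h:O\to\mathbb C^k$ be measurable functions and $F_x$, $x\in O$, random vectors. We write $F_h\Rightarrow F_x$ if
\[
\int_O\Theta(x,F_h(x))\,\dd x\to\int_O\mathbb E\,\Theta(x,F_x)\,\dd x
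\]
for every bounded continuous $\Theta$. In other words, the laws of $F_x$ form the Young measure of $F_h$. These laws are unique for almost every $x$. The convergence is preserved by continuous operations, which may depend on $x$. It is also stable under approximation: if $F_h^\epsilon\Rightarrow F_x^\epsilon$, and if as $\epsilon\to0$ we have $\limsup_h\|F_h-F_h^\epsilon\|_{L^1(O)}\to0$ and $F_x^\epsilon\to F_x$ in law, then $F_h\Rightarrow F_x$. A statement about a family indexed by $\psi$ is meant jointly for every finite set of indices.

For an even measure $\nu$ on $\R^d\setminus0$, let $Z^\nu$ be the Fourier transform of the real stationary Gaussian field with spectral measure $\nu$. Thus $Z^\nu(\psi)$ is centered Gaussian, linear in $\psi$, and
\[
\overline{Z^\nu(\psi)}=Z^\nu\bigl(\overline{\psi(-\,\cdot)}\bigr),\qquad
\mathbb E\,Z^\nu(\psi)Z^\nu(\psi')=\int\psi(\xi)\psi'(-\xi)\,\dd\nu(\xi).
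\]

\subsection{The linear wave}

Let $Ef$ be the solution of $\square_gv=0$ with data $f$. It is important that the next statement holds for all charts at once, since later the charts will depend on the second model.

\begin{proposition}\label{free}
There are smooth positive even densities $\sigma_x$ on $L_x^*M$, smooth in $x$ and homogeneous of degree $-2\alpha$ as measures, such that almost surely, in every chart,
\[
h^{-\alpha}\psi(hD)Ef\Rightarrow Z^{\sigma_x}(\psi).
\]
On the same event, for any two charts on the same ball with disjoint images, the convergence holds jointly and the two limits are independent.
\end{proposition}

\begin{proof}
Let $\mathcal U$ be the half-wave parametrix: $\square_g\mathcal U$ is smoothing, $\mathcal U(0)=I$, and $\partial_t\mathcal U(0)-i\Omega$ has order zero. Each $\mathcal U(t)$ is an elliptic Fourier integral operator of order zero associated with the null geodesic flow. The data of $Ef$ and $\operatorname{Re}\mathcal UAW$ differ by an element of $H^{\alpha+1/2}$. For $\theta\in\mathcal C_c^\infty((0,\infty);\R)$ put
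\[
v_h=h^{-\alpha}\operatorname{Re}\mathcal UA\theta(h\Omega)W.
\]
If $\theta=1$ on a large enough interval, depending on the chart and on $\supp\psi$, then $\psi(hD)(h^{-\alpha}Ef-v_h)\to0$ in $L^2$. So it suffices to study $v_h$ for countably many $\theta$.

\emph{The covariance.} For a null covector $(x,\xi)$ with $\xi(\partial_t)>0$, let $\pi(x,\xi)\in T^*N\setminus0$ be the initial point of its bicharacteristic. Extend $\pi$ evenly in $\xi$. Let $Q_h$ be a semiclassical operator on $N$, microlocalized in a compact subset of $T^*N\setminus0$, with real principal symbol $a$. Let $\mathcal K_h[Q]$ be the kernel of $h^{-2\alpha}\mathcal UAQ_hA^*\mathcal U^*$. It is uniformly bounded, by Bernstein's inequality and $2m-n=2\alpha$.

By Egorov's theorem, the restriction of $\mathcal K_h[Q]$ to equal times is $h^n$ times the kernel of a semiclassical operator. Its principal symbol is $a\circ\pi$ times a smooth positive function homogeneous of degree $-2m$. Propagation over a time $O(h)$ multiplies this symbol, to leading order, by the corresponding exponential. Hence, in local coordinates and locally uniformly in $x,y,y'$,
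\begin{equation}\label{cov}
\tfrac12\operatorname{Re}\mathcal K_h[Q](x+hy,x+hy')\to\int_{L_x^*M}e^{i\xi\cdot(y-y')}a(\pi(x,\xi))\,\dd\sigma_x(\xi),
\end{equation}
with $\sigma_x$ as in the statement. The covariance of $v_h$ is $\frac12\operatorname{Re}\mathcal K_h[\theta(h\Omega)^2]$.

This covariance tends to zero locally uniformly off the diagonal. To see this, let $q\ne q'$. By Assumption \ref{A2}, the closed set $\pi(L^*_{q'}M)$ meets $\pi(L_q^*M)$ in a null subset. Given $\epsilon>0$, we can therefore write the symbol of $\theta(h\Omega)^2$ as $a_1^2+a_2^2$, where $a_1$ vanishes near $\pi(L_{q'}^*M)$ and $\int a_2^2\circ\pi\,\dd\sigma_q<\epsilon$. With $Q_j=\Op_h(a_j)$,
\[
\mathcal K_h[\theta(h\Omega)^2]=\mathcal K_h[Q_1Q_1^*]+\mathcal K_h[Q_2Q_2^*]+O(h).
\]
Both kernels on the right are positive semidefinite. The Cauchy--Schwarz inequality and \eqref{cov} bound their sum by $C\epsilon^{1/2}+o(1)$ near $(q,q')$.

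\emph{Almost sure convergence.} We treat two charts; the proof for one is the same. After an affine change of variables, $O$ is the unit ball. For $R\in\mathbb N$, let $\mathcal E_R$ be the set of pairs $(\Xi_1,\Xi_2)$ of embeddings of $(1+1/R)\overline O$ with $\mathcal C^{d+1}$ norms at most $R$, with $R$-Lipschitz inverses, and with images at distance at least $1/R$ from each other and from $\partial M$. Norms and distances refer to an auxiliary Riemannian metric. Fix a cutoff, finitely many $\psi_i$, and a bounded Lipschitz function $\Theta$. Set
\[
\mathcal I_h(\Xi_1,\Xi_2)=\int_O\Theta\Bigl(x,\bigl(\psi_i(hD)\Xi_j^*v_h(x)\bigr)_{i,j}\Bigr)\,\dd x.
\]
The vector in the integrand is Gaussian. By the preceding paragraphs its covariance converges, uniformly in $x$ and on $\mathcal E_R$, and the part coupling the two charts tends to zero. So $\mathbb E\mathcal I_h$ converges uniformly on $\mathcal E_R$. The limit is the asserted one when $\theta=1$ on a large enough interval.

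The map $W\mapsto v_h$ has norm $O(h^{n/2})$ from $L^2(N)$ to $L^2(M)$. Thus $\mathcal I_h$ is a Lipschitz function of $W$ with constant $O(h^{n/2})$, and Gaussian concentration \cite{Ledoux} gives
\[
\mathbb P\bigl(|\mathcal I_h-\mathbb E\mathcal I_h|>\epsilon\bigr)\leq2\exp(-c\epsilon^2h^{-n}).
\]
By the entropy bound for $\mathcal C^{d+1}$ functions of $d$ variables \cite{KT}, the set $\mathcal E_R$ has an $h^n$-net, for the uniform distance, with at most $\exp(Ch^{-nd/(d+1)})$ elements. By the Borel--Cantelli lemma, almost surely $\mathcal I_h-\mathbb E\mathcal I_h\to0$ uniformly on these nets. Since $W\in B_{2,\infty}^{-n/2}$, we have $\|\dd v_h\|_{L^\infty}\leq Ch^{-1-n/2}$. Passing to the nearest point of the net therefore changes $\mathcal I_h$ by $O(h^{n/2-1})=o(1)$, and the same bound holds for $\mathbb E\mathcal I_h$. This proves almost sure uniform convergence on $\mathcal E_R$.

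Finally, countably many $R$ and $\Theta$ suffice. So do countably many $\psi$, since $v_h$ is bounded in $L^2$ and $\psi(hD)$ has norm $\sup|\psi|$.
\end{proof}

We define $\mathcal G$ to be the set of $f\in\mathcal O$ which satisfy \eqref{besov} and the conclusions of Lemma \ref{dense} and Proposition \ref{free}. From now on $f\in\mathcal G$ is fixed and $u=u_f$. Derivatives of $H$ are evaluated at $(x,u(x),\dd u(x))$.

\subsection{Recovery of the attenuation}

Define a $\mathcal C^1$ vector field, a one-form, and a function on null covectors by
\[
b=H_p,\qquad\omega=b^\flat,\qquad\tau(x,\xi)=\int_{\gamma}\omega.
\]
Here $\gamma$ is the null geodesic segment from $\{t=0\}$ to $x$ which is tangent to $\xi^\sharp$ at $x$. The function $\tau$ depends on $\xi$ only through the line $\R\xi$. Put
\[
\nu_x=e^{-\tau(x,\cdot)}\sigma_x.
\]

\begin{proposition}\label{intensity}
The function $u$ belongs locally to $B^\alpha_{2,\infty}(M^\circ)$. The conclusions of Proposition \ref{free} hold with $Ef$ and $\sigma_x$ replaced by $u$ and $\nu_x$.
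\end{proposition}

\begin{proof}
Choose smooth real vector fields $b_\epsilon$ with $\|b-b_\epsilon\|_{L^\infty}\leq\epsilon\leq1$, and let $E_\epsilon$ solve the Cauchy problem for $\square_g+b_\epsilon$. Fix $\psi$, an integer $k>\alpha$, and a small $\delta>0$. Split the data as
\[
f=f'+f'',\qquad f'=\chi_0(h\Omega/\delta)f.
\]
As $h\to0$, we have $f'\to f$ in $H^d$, so $f'\in\mathcal O$ and $u_{f'}\to u$ in $\mathcal C^1$. By \eqref{tame} and \eqref{besov},
\[
\|\psi(hD)u_{f'}\|_{L^2}\leq Ch^k\|u_{f'}\|_{H^k}\leq Ch^\alpha\delta^{k-\alpha}
\]
for small $h$. The canonical relation of $E_\epsilon$ does not depend on $\epsilon$ and changes frequencies by a bounded factor. Hence $\psi(hD)E_\epsilon f'=O(h^\infty)$ once $\delta$ is small, with a threshold independent of $\epsilon$.

The difference $w=u-u_{f'}$ has data $f''$. It solves a linear equation $(\square_g+\widetilde b_h+\widetilde c_h)w=0$, where $\widetilde b_h\to b$ uniformly and the functions $\widetilde c_h$ are uniformly bounded. For $w_\epsilon=E_\epsilon f''$, energy estimates and \eqref{besov} give
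\[
\|w_\epsilon\|_{H^1}\leq C(h/\delta)^{\alpha-1},\qquad\|w_\epsilon\|_{L^2}\leq C_\epsilon(h/\delta)^\alpha,
\]
where $C$ is independent of $\epsilon$. The function $w-w_\epsilon$ has zero data and
\[
(\square_g+\widetilde b_h+\widetilde c_h)(w-w_\epsilon)=(b_\epsilon-\widetilde b_h)w_\epsilon-\widetilde c_hw_\epsilon.
\]
Thus $\|w-w_\epsilon\|_{H^1}\leq C(\epsilon+o(1))(h/\delta)^{\alpha-1}$. Altogether,
\begin{equation}\label{compare}
\limsup_{h\to0}h^{-\alpha}\|\psi(hD)(u-E_\epsilon f)\|_{L^2}\leq C\bigl(\delta^{k-\alpha}+\epsilon\delta^{1-\alpha}\bigr).
\end{equation}
Since $E_\epsilon f$ is locally in $B^\alpha_{2,\infty}$, so is $u$. As $\delta$ is arbitrary, the left side of \eqref{compare} tends to zero with $\epsilon$.

Let $\tau_\epsilon$ be defined like $\tau$, using $b_\epsilon$. For a phase $\phi$, the first transport equation of $\square_g+b_\epsilon$ is
\[
2g^{-1}(\dd\phi,\dd a)+(\square_g\phi+b_\epsilon\phi)a=0.
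\]
So the principal symbol of $E_\epsilon$ is that of $E$ times $e^{-\tau_\epsilon/2}$. Extend this factor from the light cone to a smooth symbol $e_\epsilon$ of degree zero. Then
\[
\psi(hD)E_\epsilon f=\Op_h(\psi e_\epsilon)Ef+o(h^\alpha)\quad\text{in }L^2(O).
\]
Expand $\psi(\xi)e_\epsilon(x,\xi)$ in a rapidly convergent series of products of functions of $x$ and functions of $\xi$. Proposition \ref{free} yields
\[
h^{-\alpha}\psi(hD)E_\epsilon f\Rightarrow Z^{\sigma_x}\bigl(\psi e_\epsilon(x,\cdot)\bigr).
\]
This Gaussian family has spectral measure $e^{-\tau_\epsilon}\sigma_x$. Now let $\epsilon\to0$. The same approximations apply simultaneously in two charts.
\end{proof}

\subsection{Nonlinear interactions of two waves}\label{twowaves}

We turn to the spacelike frequencies of $\omega$. Call a chart \emph{regular} if $H_{pp}$ is nowhere a multiple of $g^{-1}$ on $\overline O$, and if $H_{ppp}$ either has no zero on $\overline O$ or vanishes near $\overline O$. Set $\ell=2$ in the first case and $\ell=1$ in the second. By Lemma \ref{dense}, every chart is regular on some smaller ball.

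For $\eta=\xi+\xi'$ spacelike, define a vector and a two-form by
\begin{equation}\label{symbol}
\begin{gathered}
c_x(\xi,\xi')=
\begin{cases}
-\frac12H_{ppp}(\cdot,\xi,\xi'),&\ell=2,\\[4pt]
\frac i2\Bigl(H_{zpp}(\cdot,\eta)-\dfrac{H_{pp}(\xi,\xi')}{G(\eta)}H_{pp}(\cdot,\eta)\Bigr),&\ell=1,
\end{cases}\\
B_x(\xi,\xi')=i\eta\wedge c_x(\xi,\xi')^\flat.
\end{gathered}
\end{equation}
The kernel $B_x$ is symmetric, and $B_x(-\xi,-\xi')=\overline{B_x(\xi,\xi')}$.

\begin{lemma}\label{nonzero}
In a regular chart, for every $x\in O$, we have $B_x\neq0$ on a dense set of the pairs $\xi,\xi'\in L_x^*M$ with spacelike sum.
\end{lemma}

\begin{proof}
These are the nonparallel pairs lying in opposite halves of the cone. They form two connected sets, exchanged by the symmetry of $B_x$. By analyticity, it suffices to exclude that $B_x$ vanishes on all of them. Suppose that it does, and replace $\xi$ by $\lambda\xi$, $\lambda>0$.

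If $\ell=2$, then $H_{ppp}(\cdot,\xi,\xi')^\flat$ is parallel to $\lambda\xi+\xi'$ for every $\lambda$, hence zero. Each half of the cone spans $T_x^*M$, so $H_{ppp}=0$, a contradiction.

If $\ell=1$, note that $\varrho=H_{pp}(\xi,\xi')/(2g^{-1}(\xi,\xi'))$ is unchanged by this scaling. Letting $\lambda\to\infty$, we find that $(H_{zpp}-\varrho H_{pp})(\cdot,\xi)$ is parallel to $\xi^\sharp$. Hence
\[
H_{zpp}(\xi,\xi)=\varrho\,H_{pp}(\xi,\xi).
\]
There is a null $\xi$ with $H_{pp}(\xi,\xi)\ne0$. For this $\xi$, the identity makes $\varrho$ independent of $\xi'$. But $\varrho$ is unbounded as $\xi'\to-\xi$.
\end{proof}

Let $\Gamma\subset\R^d\setminus0$ be the open cone of covectors which are spacelike at all points of $\overline O$.

\begin{proposition}\label{beats}
In a regular chart, for $\psi\in\mathcal C_c^\infty(\Gamma)$,
\[
h^{\ell+1-2\alpha}\psi(hD)\dd\omega\Rightarrow X_x(\psi):=\iint\psi(\xi+\xi')B_x(\xi,\xi')\,Z^{\nu_x}(\dd\xi)Z^{\nu_x}(\dd\xi').
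\]
For two regular charts on the same ball with disjoint images, the convergence holds jointly and the limits are independent.
\end{proposition}

The right side is a double Wiener--It\^o integral. It converges because $\xi,\xi'$ stay away from $0$ on the support of the integrand in $L_x^*M\times L_x^*M$, and $\nu_x$ has degree $-2\alpha$. Every spacelike covector is a sum of two null ones. So Lemma \ref{nonzero} gives
\begin{equation}\label{variance}
\mathbb EX_x(\psi)=0,\qquad\mathbb E|X_x(\psi)|^2=2\iint|\psi(\xi+\xi')B_x|^2\,\dd\nu_x\,\dd\nu_x>0\quad\text{if }\psi\ne0.
\end{equation}

\begin{proof}
After a cutoff, $u\in B^\alpha_{2,\infty}(\R^d)$ and $u$ solves the equation near $\overline O$. Write $\bu=(u,\dd u)$. Choose $\widetilde\psi\in\mathcal C_c^\infty(\Gamma)$ and $\delta>0$ so that $\widetilde\psi=1$ on the $10\delta$-neighborhood of $\supp\psi$. Use smooth multipliers to split $u=u_1+u_2+u_3$, with spectra in
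\[
\{|\xi|\leq2h^{-3/4}\},\qquad\{h^{-3/4}\leq|\xi|\leq2\delta/h\},\qquad\{|\xi|\geq\delta/h\},
\]
respectively. Bernstein's inequality and $m\geq5n+14$ give
\begin{equation}\label{pieces}
\begin{gathered}
\|\bu_2\|_{L^\infty}+\|\bu_3\|_{L^\infty}\leq Ch^{\frac34(\alpha-1-d/2)}\leq Ch^{2\alpha/3},\\
\|u_3\|_{L^2}+h\|\dd u_3\|_{L^2}\leq Ch^\alpha.
\end{gathered}
\end{equation}
Let $O'$ be a slightly larger ball than $O$. Let $F(x,z,p)$ be smooth and compactly supported in $x\in O'$, and let primes denote derivatives in $(z,p)$. We claim that
\begin{equation}\label{taylor}
\begin{split}
\psi(hD)F(\bu)={}&\psi(hD)\Bigl(F'(\bu)\widetilde\psi(hD)\bu+\tfrac12F''(\bu)(\bu_3,\bu_3)\Bigr)\\
&+O_{L^1}\bigl(h^3\|\widetilde\psi(hD)\bu\|_{L^1(O')}+h^{2\alpha}\bigr).
\end{split}
\end{equation}

Expand $F$ to second order at $\bu_1$. The cubic remainder is $O(h^{2\alpha})$ by \eqref{pieces}. The $k$th derivatives of $F(\bu_1)$, $F'(\bu_1)$ and $F''(\bu_1)$ are $O(h^{-3k/4})$. Up to $O(h^\infty)$, these coefficients therefore have spectrum in $|\xi|\leq\delta/h$. The terms without $\bu_3$ then have spectrum in $|\xi|\leq5\delta/h$, and $\psi(hD)$ annihilates them. In the terms linear in $\bu_3$, the coefficient $F'(\bu_1)+F''(\bu_1)\bu_2$ has spectrum in $|\xi|\leq3\delta/h$. So there $\bu_3$ may be replaced by $\widetilde\psi(hD)\bu$. Finally, that coefficient equals $F'(\bu)+O(h^3)$, and $F''(\bu_1)=F''(\bu)+O(h^3)$, uniformly. This proves \eqref{taylor}.

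Apply \eqref{taylor} to a cutoff of $H$, and use $-h^2\square_gu=h^2H(\bu)$. The operator on the left is elliptic on $\Gamma$, with symbol $G$. Semiclassical operators with compactly supported symbols are uniformly bounded on $L^1$. Put
\[
\mathfrak n(\psi,O)=\|\psi(hD)u\|_{L^1(O)}+h\|\psi(hD)\dd u\|_{L^1(O)}.
\]
If $\psi=1$ near $\supp\psi_0$, an elliptic parametrix gives
\[
\mathfrak n(\psi_0,O)\leq Ch\,\mathfrak n(\widetilde\psi,O')+Ch^{2\alpha}.
\]
Iterate this finitely many times with nested cutoffs and balls, starting from $\mathfrak n=O(h^\alpha)$. We obtain $\mathfrak n=O(h^{2\alpha})$ for every multiplier supported in $\Gamma$, on a ball slightly larger than $O$. The parametrix and \eqref{taylor} now yield
\begin{equation}\label{forced}
\psi_0(hD)u=\tfrac12\Op_h(\psi_0/G)\bigl(H_{pp}(h\dd u_3,h\dd u_3)\bigr)+O_{L^1}(h^{2\alpha+1})
\end{equation}
near $\overline O$, for every $\psi_0\in\mathcal C_c^\infty(\Gamma)$. Replacing $\psi_0$ by $i\xi\psi_0$ gives the corresponding formula for $h\psi_0(hD)\dd u$.

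Next apply \eqref{taylor} to a cutoff of $H_p^\flat$. Modulo $O_{L^1(O)}(h^{2\alpha+1})$, we get
\[
h^\ell\psi(hD)\omega=
\begin{cases}
\frac12\psi(hD)H_{ppp}(\cdot,h\dd u_3,h\dd u_3)^\flat,&\ell=2,\\[3pt]
\psi(hD)\bigl(u_3H_{zpp}(\cdot,h\dd u_3)+H_{pp}(\cdot,h\widetilde\psi(hD)\dd u)\bigr)^\flat,&\ell=1.
\end{cases}
\]
Insert \eqref{forced} in the second line. The coefficients are $\mathcal C^1$, so they commute with the multipliers up to $O(h)$ on $L^1$. With the same error, $h^{\ell+1}\psi(hD)\dd\omega$ is therefore the bilinear semiclassical operator with symbol $\psi(\xi+\xi')B_x(\xi,\xi')$ applied to $(u_3,u_3)$.

In the preceding formulas, discarding the frequencies of $u_3$ above $R/h$ costs $O(R^{1-\alpha}h^{2\alpha})$ in $L^1$. After this truncation, expand the bilinear symbol, including its frequency cutoffs, in a Fourier series in $(\xi,\xi')$. The result is a rapidly convergent sum of terms $a(x)\,\psi_1(hD)u\cdot\psi_2(hD)u$, with $a$ continuous and $\psi_j\in\mathcal C_c^\infty(\R^d\setminus0)$. Proposition \ref{intensity} gives their joint limit. The sum of the limiting products is a Wiener--It\^o integral without trace term, since $\psi(0)=0$. The cutoff at $\delta$ has no effect on it, because null covectors with $\xi+\xi'\in\supp\psi$ have length at least $10\delta$. Let $R\to\infty$. The statement for two charts follows from the same approximations.
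\end{proof}

\begin{lemma}\label{singular}
\begin{enumerate}
\item Every spacelike covector over $M^\circ$ belongs to $\WF(\dd\omega)$.
\item Let $\Xi_1,\Xi_2$ be charts near $x\in\R^d$ with $\Xi_1(x)\ne\Xi_2(x)$. Every covector at $x$ which is spacelike for both metrics $\Xi_j^*g$ belongs to $\WF(\Xi_1^*\dd\omega-\Xi_2^*\dd\omega)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If (1) fails, there are a regular chart and a nonzero $\psi\in\mathcal C_c^\infty(\Gamma)$ with $\psi(hD)\dd\omega=O(h^\infty)$ on $O$. This contradicts Proposition \ref{beats} and \eqref{variance}.

If (2) fails, choose a small ball near $x$ on which both charts are regular, have disjoint images, and satisfy $\psi(hD)(\Xi_1^*\dd\omega-\Xi_2^*\dd\omega)=O(h^\infty)$ for such a $\psi$. If the two values of $\ell$ differ, one of the two limits is zero. If they agree, the limits are equal and independent, hence constant. Both cases contradict \eqref{variance}.
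\end{proof}

\subsection{Recovery of the attenuation from the interactions}

A function on an open subset of a fiber bundle is \emph{fiberwise smooth} if all its derivatives along the fibers exist and are continuous in all variables. The next proposition will let us use distant points as observers.

\begin{proposition}\label{remote}
Consider two models, with data in $\mathcal G^{(1)}$ and $\mathcal G^{(2)}$, and regular charts on the same ball $O$ in which the two metrics are conformal. Suppose that
\[
\WF(\dd\omega^{(1)}-\dd\omega^{(2)})\cap(\overline O\times\Gamma')=\emptyset
\]
for a nonempty open cone $\Gamma'\subset\Gamma$. Then $\tau^{(1)}-\tau^{(2)}$ is fiberwise smooth on an open dense subset of $L^*O$.
\end{proposition}

\begin{proof}
The forms are real, so we may assume $\Gamma'=-\Gamma'$. By Proposition \ref{beats} and \eqref{variance}, the exponents $\ell+1-2\alpha$ of the two models agree. For almost every $x$, the families $X_x^{(j)}(\psi)$, $\psi\in\mathcal C_c^\infty(\Gamma')$, then have the same law. Here we first use a countable dense set of $\psi$, and then continuity in $\psi$.

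Fix such an $x$ and one component of the two-forms, so that $B$ is scalar. Let $L$ be the common light cone. Write $\nu_x^{(j)}=\rho^{(j)}\dd\xi$, where $\dd\xi$ is a positive even density on the cone which is smooth in all variables. Put $K=2d+2$, and read indices modulo $K$. By the cumulant formula for double Wiener--It\^o integrals \cite[Section 2.7]{NP}, the joint cumulant of $X_x(\psi_1),\dots,X_x(\psi_K)$ is
\begin{equation}\label{cumulant}
\frac{2^{K-1}}K\sum_{\varsigma}\int_{L^K}\prod_{i=1}^K\psi_{\varsigma(i)}(\xi_i-\xi_{i+1})\,w(\xi_1,\dots,\xi_K)\,\dd\xi_1\cdots\dd\xi_K,
\end{equation}
where $\varsigma$ runs over the permutations of $\{1,\dots,K\}$ and
\[
w(\xi_1,\dots,\xi_K)=\prod_{i=1}^KB(\xi_i,-\xi_{i+1})\rho(\xi_i).
\]
View $(\xi_1,\dots,\xi_K)$ as a polygon inscribed in $L$, with sides $\xi_i-\xi_{i+1}$. Let $\mathcal P$ be the set of polygons with all sides in $\Gamma'$. By \eqref{cumulant}, the measures with densities $w^{(1)}$ and $w^{(2)}$ on $\mathcal P$ have the same image under the map taking a polygon to its unordered list of sides. This map and both measures are invariant under the dihedral group generated by cyclic shifts and by $(\xi_1,\dots,\xi_K)\mapsto(-\xi_K,\dots,-\xi_1)$.

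We claim that almost every inscribed polygon is determined by its unordered sides, up to this group. For almost every polygon, any $d$ sides are linearly independent. Indeed, $d$ edges of a $K$-cycle form a forest, and neither half of $L$ lies in an affine hyperplane. So the vertices can be chosen successively to make these sides independent, and analyticity applies. Moreover, a set which affinely spans $\R^d$ has at most one translate in $L$, because $G(p+v)-G(p)$ is a nonconstant affine function of $p$ when $v\ne0$.

It thus suffices to fix a permutation which does not preserve cyclic adjacency, and to show that the polygon with permuted sides can almost never be inscribed. The polygons for which it can form a semialgebraic set. If this set is not null, it contains an open set on which any $d$ sides are independent. Choose a vertex $\xi_i$ whose two sides are not adjacent after the permutation. Deleting these sides from the permuted polygon leaves two chains. Each has at least one side, and one has at least $d$ sides.

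Now move $\xi_i$ to a nearby point $\xi_i+v\in L$. The shapes of both chains are unchanged. The chain with at least $d$ sides cannot move, since it affinely spans. The other one is therefore translated by $\pm v$, with a fixed sign. Each of its vertices $p$ satisfies $G(p\pm v)=0$ for all small $v$ with $G(\xi_i+v)=0$. Subtracting gives $g^{-1}(\pm p-\xi_i,v)=0$, and so $p=\pm\xi_i$. All vertices of that chain coincide, which is impossible. The claim follows.

Consequently $w^{(1)}=w^{(2)}$ almost everywhere on $\mathcal P$, hence everywhere by continuity. Evaluate at $(\xi,\xi',\xi,\xi',\dots)$, take the root of order $K/2$, and sum over the components of the two-form. We obtain
\begin{equation}\label{pair}
|B_x^{(1)}(\xi,-\xi')|^2\rho_x^{(1)}(\xi)\rho_x^{(1)}(\xi')=|B_x^{(2)}(\xi,-\xi')|^2\rho_x^{(2)}(\xi)\rho_x^{(2)}(\xi')
\end{equation}
for null $\xi,\xi'$ with $\xi-\xi'\in\Gamma'$. By continuity this holds for every $x\in O$.

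Every null $\xi$ has such a partner, namely $\xi'=\xi-2g^{-1}(\xi,\eta)\eta/G(\eta)$ for any $\eta\in\Gamma'$ not orthogonal to $\xi$. By Lemma \ref{nonzero}, an arbitrarily small perturbation of the pair makes both sides of \eqref{pair} nonzero. Extend $\xi'$ to a smooth local null section $\xi'(x)$, and take logarithms. Near the perturbed point, $\tau^{(1)}-\tau^{(2)}$ equals
\[
\log|B_x^{(1)}(\xi,-\xi'(x))|^2-\log|B_x^{(2)}(\xi,-\xi'(x))|^2
\]
plus a smooth function of $(x,\xi)$ and a continuous function of $x$. By \eqref{symbol}, it is fiberwise smooth there.
\end{proof}

\section{Recovery of the conformal structure}\label{recovery}

\subsection{Light rays and skies}

Let $U\subset M^\circ$ be open. Denote by $\mathbb V(U)$ the union of the past directed null geodesics in $M$ which start in $U$. This set is open in $M$ and contains $U$. When convenient, we extend $g$ slightly beyond $t=0$.

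Fix a function on $U$ with timelike gradient and a countable dense subset of $\R$. Let $S$ be the disjoint union of the corresponding level sets, and let $\mathcal N$ be the $(2n-1)$-dimensional manifold of null directions at points of $S$. For $r\in\mathcal N$, let $y(r)$ be its base point, and let $\gamma_r$ be the closed null geodesic segment from $\{t=0\}$ to $y(r)$ with final direction $r$. Locally, $\mathcal N$ parametrizes the unparametrized null geodesics. The observed \emph{sky} of $q$ is
\[
\Sigma_q=\{r\in\mathcal N:q\in\gamma_r,\ q\ne y(r)\}.
\]
It is nonempty exactly when $q\in\mathbb V(U)$, and is then a submanifold of dimension $n-1$. Every $r\in\Sigma_q$ extends to a smooth local choice $q'\mapsto r(q')\in\Sigma_{q'}$. Assumption \ref{A2} implies:
\begin{enumerate}
\item[(S1)] If $\Sigma\subset\mathcal N$ is a nonempty submanifold of dimension $n-1$, at most one point lies on all $\gamma_r$, $r\in\Sigma$.
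\end{enumerate}

We recall the linear picture \cite{LeBrun,Low}. A vector in $T_r\mathcal N$ is a Jacobi field $J$ along $\gamma_r$ with $g(\dot J,\dot\gamma_r)=0$, modulo tangential fields. The fields orthogonal to $\dot\gamma_r$ form a hyperplane $\mathcal J_r$, on which the Wronskian is symplectic. The conformal class near $y(r)$ determines $\mathcal J_r$, and determines this form up to a factor. For $q\in\gamma_r$, the space
\[
\Lambda(r,q)=\{J:J(q)\in\R\dot\gamma_r\}
\]
is Lagrangian in $\mathcal J_r$, and equals $T_r\Sigma_q$ if $q\ne y(r)$. The velocity of the curve $q\mapsto\Lambda(r,q)$ is the definite quadratic form $\pm|\dot J(q)|^2$. As in the usual proof that focal points are isolated, this gives:
\begin{enumerate}
\item[(S2)] The curve $q\mapsto\Lambda(r,q)$ is immersed. Every Lagrangian subspace of $\mathcal J_r$ is transversal in $\mathcal J_r$ to $\Lambda(r,q)$ for all but finitely many $q\in\gamma_r$.
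\end{enumerate}

Let $\mathcal Z=\{(r,q):q\in\gamma_r\}$, and let $\mathcal Z^\circ$ be the part where $q$ is not an endpoint. We regard $\Lambda$ as an immersion of $\mathcal Z$ into the Grassmann bundle of $\mathcal N$.

Now suppose that two models share the set $U$ and have conformal metrics there, so that they share $\mathcal N$ and $\mathcal J_r$. A \emph{patch} is a nonempty open set $\mathcal W\subset\mathcal Z^{(1)\circ}$ together with a conformal diffeomorphism $\Phi$ between open subsets of the two manifolds, such that $(r,q)\mapsto(r,\Phi(q))$ maps $\mathcal W$ diffeomorphically onto an open subset of $\mathcal Z^{(2)\circ}$.

\begin{lemma}\label{patch}
Let $\mathcal W_0\subset\mathcal Z^{(1)\circ}$ be open and nonempty, and let $\mathcal Y\subset\mathcal Z^{(2)}$ be closed. If $\Lambda^{(1)}(\mathcal W_0)\subset\Lambda^{(2)}(\mathcal Y)$, then there is a patch in $\mathcal W_0$ with image in $\mathcal Y$.
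\end{lemma}

\begin{proof}
Write $\mathcal Y$ as a countable union of compact sets near each of which $\Lambda^{(2)}$ is an embedding. By Baire's theorem, $\Lambda^{(1)}$ maps a nonempty open subset of $\mathcal W_0$ into the image of one of them. There we obtain a smooth map $(r,q)\mapsto(r,F(r,q))\in\mathcal Y$ with
\[
\Lambda^{(2)}(r,F(r,q))=\Lambda^{(1)}(r,q).
\]
It is an immersion between manifolds of equal dimension. After shrinking, it is a diffeomorphism onto an open subset of $\mathcal Z^{(2)\circ}$.

Fix $q$ and restrict $F$ to $r\in\Sigma_q^{(1)}$. By the displayed identity, its differential takes values in $\R\dot\gamma_r^{(2)}$. If the differential is nonzero somewhere, it has rank one nearby, and the image is a curve tangent to $\gamma_r^{(2)}$ at $F(r,q)$. All rays in a fiber of $F(\cdot,q)$ then pass through one point in one direction, so they coincide. This is impossible, because the fiber has dimension $n-2\geq1$.

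Hence locally $F(r,q)=\Phi(q)$. As $F$ is a submersion, $\Phi$ is a local diffeomorphism. At each point it takes an open set of null directions to null directions. A quadratic form which vanishes on an open part of the light cone is a multiple of the metric, so $\Phi$ is conformal. The factor is positive by the signature.
\end{proof}

\subsection{Singularities of the light ray transform}

For a continuous one-form $\vartheta$ on $M$, put $I\vartheta(r)=\int_{\gamma_r}\vartheta$. Thus $\tau=I\omega$ on $\mathcal N$. A covector $\eta\in T_q^*M$ which annihilates $\dot\gamma_r$ defines $\zeta\in T_r^*\mathcal N$ by
\begin{equation}\label{zeta}
\zeta(J)=\eta(J(q)).
\end{equation}
This identifies such covectors with the annihilator $\Lambda(r,q)^\perp$. They are spacelike unless they are multiples of $\dot\gamma_r^\flat$.

Let $\mathscr C$ be the manifold of such triples $(r,q,\eta)$ with $(r,q)\in\mathcal Z^\circ$ and $\eta$ spacelike. The projection $\mathscr C\to T^*M$ is a submersion, since $\ker\eta$ is transversal to the light cone. Call a triple \emph{simple} if $\zeta\notin\Lambda(r,q')^\perp$ for every $q'\in\gamma_r\setminus\{q\}$.

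\begin{lemma}\label{ray}
\begin{enumerate}
\item The set $\WF(I\vartheta)\cap T_r^*\mathcal N$ lies in the union of $\Lambda(r,q)^\perp$ over $q\in\gamma_r\cap\supp\vartheta$.
\item The simple triples form an open dense subset of $\mathscr C$.
\item If $(r,q,\eta)$ is simple and $(r,\zeta)\notin\WF(I\vartheta)$, then $(q,\eta)\notin\WF(\dd\vartheta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) In a thin neighborhood of $\gamma_r$, multiply $\vartheta$ by the characteristic function of the region between $\{t=0\}$ and the level set through $y(r)$. We may then integrate over slightly longer geodesics. The kernel of this operation is a delta density on the incidence manifold. Its twisted conormal bundle is given by \eqref{zeta}, and (1) follows from the calculus of wave front sets.

(2) First, the map $(r,q,\eta)\mapsto(r,\zeta)$ is an immersion on $\mathscr C$. A vector in the kernel of its differential does not move $r$. If it moves $q$ along $\gamma_r$, then differentiating \eqref{zeta} gives $\eta(\dot J(q))=0$ whenever $J(q)=0$. But $\dot J(q)$ can be any vector orthogonal to $\dot\gamma_r$, so $\eta$ would be null. Thus it does not move $q$, and hence not $\eta$.

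For openness, suppose that triples converging to a simple triple $(r,q,\eta)$ each have a second preimage under this map, endpoints and null covectors being allowed. By compactness of $\gamma_r$ and simplicity, the second preimages also converge to $(r,q,\eta)$. This contradicts local injectivity.

For density, we show that the pairs $(r,q)$ with $\Lambda(r,q)\ne\Lambda(r,q')$ for all $q'\ne q$ are dense in $\mathcal Z^\circ$. Otherwise there is a nonempty open set $\mathcal W_0$, on which $\Lambda$ is injective, with $\Lambda(\mathcal W_0)\subset\Lambda(\mathcal Z\setminus\mathcal W_0)$. Lemma \ref{patch}, applied to two copies of the model, gives a patch with $\Phi(q)\ne q$. This contradicts (S1). For a pair in this dense set, the spaces $\Lambda(r,q)^\perp\cap\Lambda(r,q')^\perp$ are proper subspaces of $\Lambda(r,q)^\perp$. By (S2), all but finitely many equal the line $\mathcal J_r^\perp$. The complement of their union is therefore dense.

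(3) We adapt the argument of \cite{LOSU} to one-forms. By (1) and simplicity, we may assume that $\vartheta$ is supported in a small coordinate neighborhood of $q$. Let $P$ be a pseudodifferential operator, elliptic at $(r,\zeta)$ and with small conic microsupport, such that $PI\vartheta$ is smooth. On the part of $\mathscr C$ that contributes to $PI$, the projection to $T^*\mathcal N$ is an injective immersion. By the clean composition theorem \cite[Theorem 25.2.3]{Hormander}, $Q=(PI)^*PI$ is a matrix pseudodifferential operator. Its principal symbol at $(q,\eta)$ is an integral of $v\otimes v$ over null directions $v\in\ker\eta$, with a nonnegative weight that is positive near $\dot\gamma_r$. The space $\ker\eta$ is Lorentzian of dimension $n\geq3$, so these directions span it. The kernel of the symbol is thus $\mathbb C\eta$.

Choose a compactly supported $\varphi$ in the coordinate neighborhood such that $\vartheta'=\vartheta-\dd\varphi$ has zero Euclidean divergence near $q$. Since $I\dd\varphi=0$, the distribution $Q\vartheta'$ is smooth. The pair $(Q,\operatorname{div})$ has injective principal symbol at $(q,\eta)$. Hence $(q,\eta)\notin\WF(\vartheta')$, and $\dd\vartheta=\dd\vartheta'$.
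\end{proof}

By Lemmas \ref{singular}(1) and \ref{ray}(3), every simple triple gives a point of $\WF(I\omega)$. Wave front sets are closed, so Lemma \ref{ray}(1),(2) now yield
\begin{equation}\label{wavefront}
\WF(I\omega)\cap T_r^*\mathcal N=\bigcup_{q\in\gamma_r}\Lambda(r,q)^\perp\setminus0\qquad\text{for every }r\in\mathcal N.
\end{equation}

\subsection{Recovery along light rays}

Fix two models and data in $\mathcal G^{(1)}$, $\mathcal G^{(2)}$. Call a conformal diffeomorphism $\Psi_0:U^{(1)}\to U^{(2)}$ between open subsets of the interiors \emph{admissible} if $\tau^{(1)}-\Psi_0^*\tau^{(2)}$ is fiberwise smooth on an open dense subset of $L^*U^{(1)}$. No condition on the time orientation is imposed.

\begin{proposition}\label{extend}
An admissible map extends to a conformal diffeomorphism $\Psi:\mathbb V(U^{(1)})\to\mathbb V(U^{(2)})$ which preserves the time orientation. The restriction of $\Psi$ to $\mathbb V(U^{(1)})\cap\{t>0\}$ is again admissible.
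\end{proposition}

\begin{proof}
Identify the two sets with one set $U$. We use the Kuratowski--Ulam theorem in the following form: for a submersion, an open dense subset of the domain is dense in the fibers over a residual set of values. Build $S$ from levels of the time function of the first model. The levels can then be chosen so that $\tau^{(1)}-\tau^{(2)}$ is fiberwise smooth on an open dense set $\mathcal N'\subset\mathcal N$. The tangent space of the fiber at $r$ is $\Lambda(r,y(r))$, so
\begin{equation}\label{endpoint}
\WF(I^{(1)}\omega^{(1)}-I^{(2)}\omega^{(2)})\cap T_r^*\mathcal N\subset\Lambda(r,y(r))^\perp,\qquad r\in\mathcal N'.
\end{equation}

\emph{Step 1: patches are dense.} The subspace in \eqref{endpoint} occurs in \eqref{wavefront} for both models. Hence the two unions in \eqref{wavefront} agree for $r\in\mathcal N'$. Given $q\in\gamma_r^{(1)}$, the space $\Lambda^{(1)}(r,q)^\perp$ is therefore the union of its intersections with the spaces $\Lambda^{(2)}(r,q')^\perp$. By (S2) there are only finitely many different intersections, so one of them is the whole space. That is, $\Lambda^{(1)}(r,q)=\Lambda^{(2)}(r,q')$ for some $q'\in\gamma_r^{(2)}$. By compactness of the segments this extends to every $r\in\mathcal N$. Lemma \ref{patch} shows that patches cover an open dense subset of $\mathcal Z^{(1)\circ}$.

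\emph{Step 2: patches agree.} Let $(\mathcal W,\Phi)$ be a patch. Consider the triples $(r,q,\eta)$ over $\mathcal W$ with $r\in\mathcal N'$ such that both $(r,q,\eta)$ and $(r,\Phi(q),\Phi_*\eta)$ are simple. They form an open dense set. The two triples define the same $\zeta$. Let $\chi$ be a cutoff with small support which equals $1$ near $q$. By Lemma \ref{ray}(1), microlocally at $(r,\zeta)$,
\[
I^{(1)}\bigl(\chi(\omega^{(1)}-\Phi^*\omega^{(2)})\bigr)=I^{(1)}\omega^{(1)}-I^{(2)}\omega^{(2)}.
\]
The right side is microlocally smooth there, by \eqref{endpoint} and simplicity. Lemma \ref{ray}(3) gives
\begin{equation}\label{match}
(q,\eta)\notin\WF(\dd\omega^{(1)}-\Phi^*\dd\omega^{(2)}).
\end{equation}

Now let $(r,q)$ and $(r',q)$ be any two points in patches with maps $\Phi$ and $\Phi'$. Some spacelike $\eta\in T_q^*M^{(1)}$ annihilates the directions of both rays. Since $\mathscr C\to T^*M$ is a submersion, \eqref{match} holds for $\Phi$ on an open dense set of covectors near $(q,\eta)$. The same is true for $\Phi'$. So arbitrarily near $(q,\eta)$ there are covectors outside $\WF(\Phi^*\dd\omega^{(2)}-\Phi'^*\dd\omega^{(2)})$. By Lemma \ref{singular}(2), $\Phi(q)=\Phi'(q)$.

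\emph{Step 3: the global map.} For a residual set of $q\in\mathbb V(U^{(1)})$, the patches cover a dense subset of $\Sigma_q^{(1)}\times\{q\}$. For such $q$, Step 2 gives a point lying on all $\gamma_r^{(2)}$, $r\in\Sigma_q^{(1)}$.

An arbitrary $q\in\mathbb V(U^{(1)})$ is a limit of such points $q_k$. Pass to a subsequence for which the corresponding points of the compact manifold $M^{(2)}$ converge. Every $r\in\Sigma_q^{(1)}$ is a limit of elements of $\Sigma_{q_k}^{(1)}$. So the limit point lies on all $\gamma_r^{(2)}$, $r\in\Sigma_q^{(1)}$. By (S1), it is the only such point; call it $\Psi(q)$. The same compactness argument shows that $\Psi:\mathbb V(U^{(1)})\to\mathbb V(U^{(2)})$ is continuous. By (S1), $\Psi(q)=\Phi(q)$ whenever $(r,q)$ lies in a patch with map $\Phi$.

To prove smoothness, choose two smooth local sections $r_1(q),r_2(q)\in\Sigma_q^{(1)}$ which are close and distinct. The two geodesics $\gamma_{r_i(q)}^{(2)}$ meet at $\Psi(q)$ in different directions. Parametrize them by the time coordinate. The difference of some spatial coordinate then has a simple zero at the time of $\Psi(q)$, and the implicit function theorem applies.

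Exchanging the models gives a smooth map $\widetilde\Psi$ in the opposite direction. By (S1), $y(r)$ is not constant on $\Sigma_q^{(1)}$. So $y(r)\ne\Psi(q)$ on a nonempty open subset of $\Sigma_q^{(1)}$, and that subset lies in $\Sigma_{\Psi(q)}^{(2)}$. Both $q$ and $\widetilde\Psi(\Psi(q))$ lie on all of its rays in $M^{(1)}$, so they coincide. By symmetry, $\Psi$ is a diffeomorphism.

By continuity, $\Psi$ maps each closed segment $\gamma_r^{(1)}$ into $\gamma_r^{(2)}$. It is therefore conformal, as in Lemma \ref{patch}. For $y\in S$, apply (S1) to the set of all directions at $y$; this gives $\Psi(y)=y$. As $S$ is dense, $\Psi$ is the identity on $U$. It maps $\gamma_r^{(1)}$ injectively into $\gamma_r^{(2)}$ and takes the future endpoint to the future endpoint. Hence it preserves the time orientation.

\emph{Step 4: admissibility.} By Steps 1 and 2, over a dense set of points of $\mathbb V(U^{(1)})\cap\{t>0\}$ there are spacelike covectors outside $\WF(\dd\omega^{(1)}-\Psi^*\dd\omega^{(2)})$. Every nonempty open subset of this region therefore contains the image of a chart $\Xi$ such that $\Xi$ and $\Psi\circ\Xi$ satisfy the hypotheses of Proposition \ref{remote}. That proposition shows that $\Psi$ is admissible.
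\end{proof}

\subsection{Recovery of the causal past}

\begin{proof}[Proof of Theorem \ref{main}]
Identify $U^{(1)}$ and $U^{(2)}$ by $\Psi_0$, and apply Proposition \ref{intensity} to the common function $u$ in a common chart. Neither limit is zero, so $\alpha^{(1)}=\alpha^{(2)}$. Uniqueness of the limit gives
\[
e^{-\tau^{(1)}(x,\cdot)}\sigma_x^{(1)}=e^{-\tau^{(2)}(x,\cdot)}\sigma_x^{(2)}
\]
for almost every $x$, hence for every $x$. The supports of these measures are the light cones, so $\Psi_0$ is conformal. Comparing the densities shows that $\tau^{(1)}-\tau^{(2)}$ is smooth. Thus $\Psi_0$ is admissible.

Apply Proposition \ref{extend} twice. It remains to check, in either model, that
\[
\mathbb V\bigl(\mathbb V(U)\cap\{t>0\}\bigr)=J^-(U).
\]
The left side is contained in the right. Conversely, let $q\in J^-(U)$. Since $U$ is open, $q$ lies in the chronological past $I^-(y)$ of some $y\in U$. Follow any future null geodesic from $q$ until it first leaves $I^-(y)$, at a point $q'$ with $t(q)<t(q')\leq t(y)$. By global hyperbolicity, $J^-(y)$ is closed, so $q'\in J^-(y)\setminus I^-(y)$. Hence $q'=y$ or $q'$ is joined to $y$ by a null geodesic \cite[Chapter 14]{ONeill}. Thus $q'\in\mathbb V(U)\cap\{t>0\}$, and $q$ belongs to the left side.
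\end{proof}

\section{Discussion}\label{discussion}

Without the nonlinearity, the unknown past can be absorbed into the unknown initial spectrum.

\begin{proposition}\label{linear}
Let $H=0$, and let $g^{(1)},g^{(2)}$ be metrics on $M$ as in the introduction which agree for $t\geq t_0$, where $0<t_0<T$. For every law \eqref{law} for $g^{(1)}$, there is a law \eqref{law} for $g^{(2)}$ such that the two solutions have the same distribution on $\{t\geq t_0\}$.
\end{proposition}

\begin{proof}
Let $\mathcal S$ propagate the data to time $t_0$ with $g^{(1)}$, and then back to time $0$ with $g^{(2)}$. This is a real linear automorphism of every $H^s$. By the half-wave decomposition, it is the sum of an elliptic Fourier integral operator $\mathcal F$ of order zero and an operator which gains one derivative. Choose a unitary Fourier integral operator $V$ with the same canonical transformation as $\mathcal F$, for instance by composing unitary half-wave propagators. Then $VW$ is again a complex white noise, and
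\[
\mathcal Sf=\mathcal Sf_*+\mathcal S(A+A')V^{-1}(VW).
\]
This has the form \eqref{law}, with principal part $\mathcal FAV^{-1}$. The solutions with data $f$ and $\mathcal Sf$ agree for $t\geq t_0$.
\end{proof}

The nonlinear equation escapes this obstruction because its intensity is not smooth. Formula \eqref{wavefront} shows that every point along a ray leaves a singularity in it, and no smooth initial spectrum can imitate these singularities.

We end with the limits of Theorem \ref{main}. It recovers the manifold and the conformal structure; we make no claim about the recovery of $H$. It uses the record $u|_U$ at arbitrarily high frequencies, and it comes with no stability estimate. The restriction $n\geq3$ is used in Lemmas \ref{patch} and \ref{ray}. We do not know whether Assumption \ref{A2} can be removed; it fails on a round sphere once light has had time to reach the antipode. Finally, the theorem does not cover the nonlinearities $H(x,u)$ of \cite{HUZ1}, for which $\omega=0$. The quasi-invariance of Gaussian measures under the cubic wave flow in three space dimensions \cite{GOTW} suggests that in that case one sample of a regular Gaussian wave may not suffice.

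\end{document}
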